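\documentclass[12pt,a4paper,leqno]{article}

\usepackage[american]{babel}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}

\renewcommand{\phi}{\varphi}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Sphere}{\mathbb{S}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{Thm}[subsection]{Theorem}
\newtheorem{Prop}[subsection]{Proposition}
\newtheorem{Cor}[subsection]{Corollary}
\newtheorem{Lem}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{Facts}[subsection]{Facts}
\newtheorem{Ex}[subsection]{Example}
\newtheorem{Num}[subsection]{}

\allowdisplaybreaks

\title{\bf Weyl Tensors, Products of Spheres, Multiplicative Characters,
and a Sharp Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

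\begin{document}

\maketitle

\begin{abstract}
We determine the largest value of $\theta$ for which the equation
\[W^2+W^\#=\theta W\]
is solved by a Weyl tensor $W$ of norm $1$ in dimension $n\geq33$.
It is attained only by $\Sphere^{\lfloor n/2\rfloor}\times\Sphere^{\lceil n/2\rceil}$,
which proves a conjecture of B\"ohm and Wilking in these dimensions.
For diagonal tensors the same holds for all $n\geq4$.
We also construct diagonal solutions from multiplicative characters of every
possible order, and count them for large fields. This proves a conjecture of
Deninger, Grundh\"ofer and Kramer.
\end{abstract}

\section{Introduction}

Under the Ricci flow, the curvature tensor $R$ satisfies a heat equation with
reaction term $2Q(R)$, where $Q(R)=R^2+R^\#$. Convergence theorems such as those
in \cite{Hui,BW} rest on the ODE $\frac{d}{dt}R=Q(R)$. Its invariant rays are
given by the equation
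\[
 Q(R)=\theta R,
\]
and every solution other than the round sphere limits the curvature conditions
to which this method applies. We consider solutions in dimension $n\geq 4$ which
are Einstein and have a Weyl part $W\neq0$. Then $Q(W)=\theta W$, and the number
\[
 \hat\theta=\frac{|\theta|}{\sqrt2\,\|W\|}
\]
is invariant under scaling.

Deninger, Grundh\"ofer and Kramer \cite{DGK} studied \emph{diagonal} solutions,
for which the $e_i\wedge e_j$ are eigenvectors, for some orthonormal basis
$e_1,\ldots,e_n$. Their main theorem provides such solutions for all $n\geq4$,
relates those with two eigenvalues to strongly regular graphs, and gives
solutions built from multiplicative characters of orders $2$, $3$ and $4$ of a
finite field $\FF_q$. They conjectured that there is a translation invariant
solution on $\FF_q$ for every $q\geq4$ \cite[Conj.~8.1]{DGK}.

The other natural question is how large $\hat\theta$ can be. The Einstein product
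$\Sphere^k\times\Sphere^\ell$, with $k=\lfloor n/2\rfloor$ and
$\ell=\lceil n/2\rceil$, has the value
\[
 \hat\theta_n=\sqrt{\frac{(k-1)(\ell-1)(n-1)}{k\ell(n-2)}}.
\]
We call it the \emph{balanced product}. B\"ohm and Wilking conjectured that
$\hat\theta_n$ is the maximum over all solutions, diagonal or not, if $n\geq12$;
see \cite[Conj.~A]{Pol}. We know of no published proof in any of these dimensions.
(We recall reports of unpublished work of B\"ohm and Wilking for sufficiently
large $n$, which we could not check.) The closest earlier result is in J\"ager's
thesis \cite{Jae}, which shows under additional hypotheses that
$\Sphere^k\times\Sphere^k$ is the only maximizer. We therefore claim no priority
for the diagonal case in even dimensions. We prove the following.

\begin{Thm}\label{MainA}
Let $n\geq4$.
\begin{enumerate}[\rm(i)]
\item Let $R$ be an Einstein algebraic curvature tensor in dimension $n$ with
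Weyl part $W\neq0$ and $Q(R)=\theta R$. If $n\geq33$, or if $R$ is diagonal, then
\[\hat\theta\leq\hat\theta_n.\]
Equality holds precisely if $W$ is, up to scaling and rotation, the Weyl tensor of
the balanced product. In the remaining cases, $\hat\theta<\sqrt{10/11}$.
\item Let $n=q$ be a prime power, and let $H\subseteq\FF_q^\times$ be a subgroup of
index $m\geq2$ containing $-1$. Then there is a diagonal solution, invariant under
the translations of $\FF_q$, whose stabilizer in $\FF_q^\times$ is exactly $H$.
It has $\theta>0$ if $m\geq3$. If $q\geq4m^2$, then up to scaling exactly
$2^{m-1}-1$ nonzero diagonal Weyl solutions are invariant under $H$ and the
translations.
\end{enumerate}
\end{Thm}

The case $H=\{\pm1\}$ of (ii) proves the conjecture in \cite{DGK}.
Part (i) yields an inequality for arbitrary Weyl tensors.

\begin{Cor}\label{Cubic}
Every Weyl tensor $W$ in dimension $n\geq33$ satisfies
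\[
 \langle W^2+W^\#,W\rangle\leq\sqrt2\,\hat\theta_n\|W\|^3,
\]
with equality only for the nonnegative multiples of the Weyl tensor of the balanced
product, up to rotation. For $n\leq32$ the inequality holds with the constant
$\sqrt{20/11}$. In particular, $\sqrt2$ is the best constant that is valid in all
dimensions.
\end{Cor}

For comparison, the general estimate in \cite{Cat} has the constant $5$ in this
normalization; see \cite{FH} for refinements. For nondiagonal tensors in dimensions
$12\leq n\leq32$, the conjecture of B\"ohm and Wilking is not settled here.

Part (i) is proved in Sections~\ref{MatrixSection}--\ref{TraceSection}. We first
show that it holds if $W$ has a large eigenvalue on symmetric matrices. To find
such an eigenvalue, we observe that the contractions of $W$ with vectors are
eigenvectors of one operator on $3$-tensors, all for the same eigenvalue, and we
compare this multiplicity with the traces of the operator.
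Part (ii) is Theorem~\ref{CharThm} below.

\section{The Riemannian background}

We use the conventions of \cite[\S2]{DGK}. Let $V$ be a euclidean vector space with
orthonormal basis $e_1,\ldots,e_n$. An algebraic curvature tensor $R$ is a
selfadjoint endomorphism of $\bigwedge^2V$ satisfying the Bianchi identity. We put
$R_{ijkl}=\langle R(e_i\wedge e_j),e_k\wedge e_l\rangle$ and $\|R\|^2=\tr(R^2)$.
A \emph{Weyl tensor} is an algebraic curvature tensor with vanishing Ricci tensor.

\begin{Facts}\label{Standard}
The following is standard, see \cite{Hui,BW,Fox}. We have
\begin{equation}\label{Hamilton}
 Q(R)_{ijkl}=\sum_{p,q}\left(\tfrac12R_{ijpq}R_{klpq}
 +R_{ipkq}R_{jplq}-R_{iplq}R_{jpkq}\right).
\end{equation}
If $W$ is a Weyl tensor, then so is $Q(W)$, and
$Q(r\,\id+W)=(n-1)r^2\id+Q(W)$. The function $\langle Q(W),W\rangle$ has the
gradient $3Q(W)$. Its maximum on the unit sphere of Weyl tensors is therefore
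attained at a solution of $Q(W)=\theta W$, and equals $\theta=\sqrt2\,\hat\theta$.
\end{Facts}

\begin{Num}
For a Weyl tensor $W$ we put
\[
 N=2\|W\|^2=\tfrac12\sum W_{ijkl}^2.
\]
We identify $V\otimes V$ with the $n\times n$-matrices and define a selfadjoint
operator $M$ by
\[
 M(Y)_{ik}=\sum_{j,l}W_{ijkl}Y_{jl}.
\]
It commutes with transposition and annihilates the identity matrix. Thus $M=A+B$,
where $A$ vanishes on the skew-symmetric and $B$ on the symmetric matrices. By the
Bianchi identity, $B(Y)_{ik}=\frac12\sum W_{ikjl}Y_{jl}$, so $B$ is $W$ itself
on $\bigwedge^2V$. Since $\tr(M^2)=2N$, we obtain
\[
 \tr(A^2)=\tfrac32N\quad\text{and}\quad\tr(B^2)=\tfrac12N.
\]
\end{Num}

\begin{Ex}[Products of round spheres]\label{ProductEx}
Let $n=k+\ell$, with $k,\ell\geq2$. The product of spheres
$\Sphere^k\times\Sphere^\ell$ with curvatures $\frac1{k-1}$ and $\frac1{\ell-1}$
gives a diagonal solution with $\theta=1$ and
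\[
 \hat\theta^{-2}=N=1+\frac1{k-1}+\frac1{\ell-1}-\frac1{n-1}
 =\frac{k\ell(n-2)}{(k-1)(\ell-1)(n-1)}.
\]
We note that $\hat\theta_n<1$, that $\hat\theta_n\to1$, and that
$\hat\theta_n^2>\frac{10}{11}$ for $n\geq33$, while
$\hat\theta_n^2<\frac{10}{11}$ for $n\leq32$.
\end{Ex}

\begin{Ex}[The complex projective plane]\label{CPEx}
The Weyl tensor of $\CC\mathrm P^2$ with $\theta=1$ has the nonzero eigenvalues
$\frac23,-\frac13,-\frac13$. Extended by zero, it is a solution with
$\hat\theta^2=\frac34$ in every dimension $n\geq4$. This exceeds $\hat\theta_n^2$
for $n\leq11$, so some restriction on $n$ is needed for nondiagonal tensors.
\end{Ex}

\section{The matrix equations}\label{MatrixSection}

For Theorem~\ref{MainA}(i) we may assume that $\theta\neq0$, and rescale.
In Sections~\ref{MatrixSection}--\ref{TraceSection}, $W$ is thus a Weyl tensor with
\[
 Q(W)=W\neq0,\qquad\text{whence}\quad\hat\theta^{-2}=N.
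\]
We put $\lambda_0=\frac n{n-1}$.

\begin{Num}\label{Setup}
Let $h$ be a traceless symmetric matrix of norm $1$ with $A(h)=\lambda h$.
(For $\lambda\neq0$, every eigenvector is traceless.) We choose the basis so that
$h$ is diagonal, and we also view $h$ as the column vector of its diagonal entries
$h_i$. The matrix
\[
 S=(W_{ijij})
\]
lies in the space $\mathcal S$ of symmetric matrices with zero diagonal and zero
row sums, and $Sh=\lambda h$. We have $\|S\|^2\leq N$, with equality if and only
if $W$ is diagonal in this basis. We put
\[
 m_r=\sum_ih_i^r,\qquad z_{ij}=(h_i-h_j)^2,\qquad
 \sigma=\max_{|I|=4}\ \sum_{i\in I}(h_i-\bar h_I)^2,
\]
where $\bar h_I$ is the mean of the $h_i$ with $i\in I$. Then $z_{ij}\leq2$ and
$0<\sigma\leq1$. Finally, let $g$ be the squared norm of the orthogonal projection
of $hh^T$ to $\mathcal S$.
\end{Num}

\begin{Lem}\label{Projection}
We have
\[
 \lambda^2\leq g\|S\|^2,\qquad g\leq1-\tfrac14\sigma^2,\qquad
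 g\leq\lambda_0^2\hat\theta_n^2.
\]
If $\lambda\geq\lambda_0$, then $\hat\theta\leq\hat\theta_n$, with equality only
for the balanced product.
\end{Lem}
\begin{proof}
The first inequality holds because $\lambda=\langle S,hh^T\rangle$.
The off-diagonal part of $hh^T$ has squared norm $1-m_4$, and $\sigma^2\leq4m_4$.
This gives the second inequality. The row sums of the off-diagonal part are $-h_i^2$.
To project it to $\mathcal S$ we subtract $a_i+a_j$ from its $(i,j)$-entry, where
$(n-2)a_i=\frac1{2(n-1)}-h_i^2$. Hence
\[
 g=1-m_4+2\sum_ia_ih_i^2=1-\frac n{n-2}m_4+\frac1{(n-1)(n-2)}.
\]

We claim that a vector which minimizes $m_4$ subject to $m_1=0$ and $m_2=1$ has
only two distinct entries. By the Lagrange conditions of first and second order,
its entries are roots of a monic cubic $p$, and $\sum p'(h_i)\xi_i^2\geq0$ whenever
$\sum\xi_i=\sum h_i\xi_i=0$. Suppose that three distinct roots $\zeta$ occur, with
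multiplicities $n_\zeta$. At the middle root $p'$ is negative, so this root occurs
only once, as the choice $\xi=e_i-e_j$ shows. Now put $\xi_i=1/(n_\zeta p'(\zeta))$
for $h_i=\zeta$. This is admissible, since $\sum1/p'(\zeta)=\sum\zeta/p'(\zeta)=0$.
As $n\geq4$, we get the contradiction
\[
 \sum_ip'(h_i)\xi_i^2=\sum_\zeta\frac1{n_\zeta p'(\zeta)}
 <\sum_\zeta\frac1{p'(\zeta)}=0.
\]
If there are two entries, with multiplicities $k$ and $\ell$, then
$m_4=\frac n{k\ell}-\frac3n$. This is smallest for $|k-\ell|\leq1$, and then
$g=\lambda_0^2\hat\theta_n^2$. The third inequality follows.

For $\lambda\geq\lambda_0$ we obtain
$N\geq\|S\|^2\geq\lambda^2/g\geq\hat\theta_n^{-2}$. If equality holds, then $W$ is
diagonal, $h$ has two entries with $|k-\ell|\leq1$, and $S$ is proportional to the
projection of $hh^T$. So $S$ is invariant under
$\mathrm{Sym}(k)\times\mathrm{Sym}(\ell)$. The invariants in $\mathcal S$ form a
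line, which is spanned by the solution in Example~\ref{ProductEx}.
\end{proof}

\begin{Lem}\label{Eigen}
We have
\begin{align}
 \lambda(1-\lambda)+\sum_{i<j}S_{ij}^2z_{ij}&\leq\tfrac\sigma2(N-\|S\|^2),\label{First}\\
 (\lambda-\tfrac1{n-1})(\lambda_0-\lambda)&\leq\tfrac\sigma2(N-\|S\|^2).\label{Second}
\end{align}
If $-\lambda$ is the operator norm $\|A\|_\op$, then
$|\lambda|+\frac12\lambda^2\leq\frac34N$.
\end{Lem}
\begin{proof}
Let $\tau\in\{0,1\}$ and $R=W+\frac\tau{n-1}\id$. Then $Q(R)=R$, the Ricci tensor
is $\tau\,\id$, and $\sum_iR_{ipiq}h_i=\rho h_p\delta_{pq}$ for
$\rho=\lambda-\frac\tau{n-1}$. By (\ref{Hamilton}), we have for all $i,j$
\[
 R_{ijij}=\kappa_{ij}+\sum_{p,q}R_{ipiq}R_{jpjq},\quad\text{where}\quad
 \kappa_{ij}=\sum_{p,q}\left(\tfrac12R_{ijpq}^2-R_{ipjq}R_{iqjp}\right).
\]
Summation over $j$ gives $\sum_j\kappa_{ij}=\tau-\tau^2=0$. If we multiply by
$h_ih_j$ and sum, we therefore obtain
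\[
 \rho^2-\rho=\sum_{i<j}\kappa_{ij}z_{ij}.
\]
For $i\neq j$ we have, with $k,l\notin\{i,j\}$,
\[
 \kappa_{ij}=R_{ijij}^2+\sum_k(W_{ijik}^2+W_{jijk}^2-W_{kikj}^2)
 +\sum_{k<l}(W_{ijkl}^2+2W_{iklj}W_{iljk}).
\]
We compare the contributions of the components of $W$ to $\rho^2-\rho$ and to
$N-\|S\|^2$.

A component $W_{ijik}$ with three distinct indices contributes $4W_{ijik}^2$ to
the latter. It contributes $2(h_i-h_j)(h_i-h_k)W_{ijik}^2$ to the former, and
\[
 -\sigma\leq-\tfrac12z_{jk}\leq2(h_i-h_j)(h_i-h_k)\leq z_{ij}+z_{ik}\leq3.
\]
For a set $\{i,j,k,l\}$ of four indices, put $a=W_{ijkl}$, $b=W_{iklj}$ and
$c=W_{iljk}$, so that $a+b+c=0$. Put $p_1=\frac12(h_i+h_j-h_k-h_l)$, and define
$p_2,p_3$ by permuting $j,k,l$ cyclically. Then $p_1^2+p_2^2+p_3^2\leq\sigma$ and
$z_{ij}+z_{kl}=2(p_2^2+p_3^2)$. The contribution to $N-\|S\|^2$ is
$4(a^2+b^2+c^2)$. The contribution to $\rho^2-\rho$ is
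\[
 -2\left((a^2+2bc)p_1^2+(b^2+2ca)p_2^2+(c^2+2ab)p_3^2\right),
\]
which has absolute value at most $2\sigma(a^2+b^2+c^2)$. Altogether,
\[
 -\tfrac\sigma2(N-\|S\|^2)\leq\rho^2-\rho-\sum_{i<j}R_{ijij}^2z_{ij}
 \leq\tfrac34(N-\|S\|^2).
\]
The left inequality gives (\ref{First}) for $\tau=0$ and (\ref{Second}) for $\tau=1$.

For two different pairs, the sum of the numbers $z_{ij}$ is at most $3$. Hence at
most one pair has $z_{ij}>\frac32$. Also $|S_{ij}|\leq\|A\|_\op$, as one sees by
evaluating the quadratic form of $A$ on $e_i\otimes e_i-e_j\otimes e_j$. If
$-\lambda=\|A\|_\op$, then
$\sum_{i<j}S_{ij}^2z_{ij}\leq\frac34\|S\|^2+\frac12\lambda^2$, and the right
inequality for $\tau=0$ gives the last claim.
\end{proof}

This already settles the diagonal case.

\begin{Thm}\label{Diagonal}
If $W$ is diagonal, then $\hat\theta\leq\hat\theta_n$, with equality only for the
balanced product.
\end{Thm}
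\begin{proof}
We form $S$ in a basis in which $W$ is diagonal, so $N=\|S\|^2$. Every unit
eigenvector of $S$ with sum zero gives a matrix $h$ as in \ref{Setup}. By
(\ref{Second}), no eigenvalue of $S$ lies strictly between $\frac1{n-1}$ and
$\lambda_0$. Suppose that all eigenvalues are at most $\frac1{n-1}$. Testing with
$e_i+e_j$ shows that $S_{ij}\leq\frac1{n-1}$. Since $S_{ij}=S_{ij}^2+(S^2)_{ij}$ for
$i\neq j$, we get
\[
 \|S\|^2=\sum S_{ij}^3+\tr(S^3)\leq\tfrac2{n-1}\|S\|^2,
\]
which is impossible. Hence some eigenvalue is at least $\lambda_0$, and
Lemma~\ref{Projection} applies.
\end{proof}

\section{The case of a large eigenvalue}

For general $W$, the spectrum of $A$ has no such gap. However, an eigenvalue
of intermediate size forces $N$ to be large.

\begin{Prop}\label{Large}
Suppose that $N\leq\frac{11}{10}$ and $\|A\|_\op^2>\frac25$. Then
$\hat\theta\leq\hat\theta_n$, with equality only for the balanced product.
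\end{Prop}
\begin{proof}
We choose $h$ with $|\lambda|=\|A\|_\op$. Since
$\sqrt{2/5}+\frac15>0.83>\frac34N$, the last claim of Lemma~\ref{Eigen} shows that
$\lambda$ is positive. Thus $\lambda>\frac58$. By Lemma~\ref{Projection} we may
assume that $\lambda<\lambda_0$.

Suppose first that $\lambda\leq\frac45$. From (\ref{First}), $\sigma\leq1$ and the
Cauchy--Schwarz inequality for $\lambda=\sum S_{ij}h_ih_j$ we have
\[
 N-\frac{2\lambda(1-\lambda)}\sigma\geq\sum_{i\neq j}S_{ij}^2(1+z_{ij})
 \geq\frac{\lambda^2}\Delta,
 \quad\text{where}\quad\Delta=\sum_{i\neq j}\frac{h_i^2h_j^2}{1+z_{ij}}.
\]
Now $\frac1{1+z}\leq1-\frac z3$ for $0\leq z\leq2$. With $c=\frac25m_3$ and
$f_i=h_i(h_i-c)$, this gives
\[
 1-\Delta\geq m_4+\tfrac23(m_4-m_3^2)
 =\tfrac53\sum_i\left(f_i^2+\tfrac32c^2h_i^2\right).
\]
Let $I$ be a set of four indices which realizes $\sigma$. Then
$\sum_Ih_i^2\geq\sigma$ and $\sum_If_i=\sum_I(h_i-\frac c2)^2-c^2\geq\sigma-c^2$.
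Since $f_i^2\geq\frac\sigma2f_i-\frac{\sigma^2}{16}$, we get
$\sum_If_i^2\geq\frac{\sigma^2}4-\frac\sigma2c^2$, and therefore
$\Delta\leq1-\frac5{12}\sigma^2$. The inequality
$\frac1{1-\xi}\geq\frac34+\frac94\xi$, valid for $\xi<1$, now yields
\[
 N\geq\frac{2\lambda(1-\lambda)}\sigma
 +\left(\tfrac34+\tfrac{15}{16}\sigma^2\right)\lambda^2.
\]
For fixed $\sigma\leq1$ the right-hand side is concave in $\lambda$. By the
inequality of the arithmetic and geometric means, it is at least
\[
 \tfrac34\lambda^2+3\left(\tfrac{15}{16}\lambda^4(1-\lambda)^2\right)^{1/3}.
\]
This exceeds $1.108$ at $\lambda=\frac58$ and $1.22$ at $\lambda=\frac45$.
So $N>\frac{11}{10}$, a contradiction.

It remains to treat $\frac45<\lambda<\lambda_0$. By (\ref{Second}) and
Lemma~\ref{Projection} we have $N\geq F(\lambda)$, where
\[
 F(\xi)=\frac{\xi^2}g+\frac2\sigma\Big(\xi-\frac1{n-1}\Big)(\lambda_0-\xi).
\]
This function is strictly concave, because $1/g\leq N/\lambda^2<2\leq2/\sigma$.
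Moreover,
\[
 F(\tfrac45)\geq\frac{16}{25}\Big(1+\frac{\sigma^2}4\Big)+\frac8{25\sigma}
 \geq\frac{28}{25}>N.
\]
It follows that $N>F(\lambda_0)=\lambda_0^2/g\geq\hat\theta_n^{-2}$.
\end{proof}

\section{Eigenvalues from traces}\label{TraceSection}

In this section we show that the second hypothesis in Proposition~\ref{Large}
follows from the first.

\begin{Prop}\label{Small}
If $N\leq\frac{11}{10}$, then $\|A\|_\op^2>\frac25$.
\end{Prop}

The dimension does not occur in this statement. For $e\in V$, let $W_e$ denote
the $3$-tensor obtained by inserting $e$ into the first argument of $W$. For the
proof we replace $V$ by the orthogonal complement of $\{e\mid W_e=0\}$. So we may
assume that $e\mapsto W_e$ is injective. We still have $n\geq4$, as $W\neq0$.

\begin{Num}
We diagonalize $W$ and write $W_{ijkl}=\sum_a\beta_a(X_a)_{ij}(X_a)_{kl}$, with
skew-symmetric matrices $X_a$ such that $\tr(X_aX_b)=-2\delta_{ab}$. Then
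$M=\sum\beta_aX_a\otimes X_a$. We put
\[
 P=A^2,\qquad P'=B^2,\qquad D=-\sum\beta_a^2X_a^2,
\]
and $P_{ij,kl}=\langle P(e_i\otimes e_j),e_k\otimes e_l\rangle$, and similarly for
$P'$. Then $\tr(D)=N$, and
\begin{equation}\label{Rules}
\begin{gathered}
 \sum_a\beta_aX_aYX_a=-M(Y),\qquad M(X_a)=\beta_aX_a,\qquad\sum_a\beta_aX_a^2=0,\\
 \sum_{a,b}\beta_a\beta_b(X_aX_b)_{ij}(X_aX_b)_{kl}=(P+P')_{ik,jl},\qquad
 \sum_a\beta_a^2(X_a)_{ij}(X_a)_{kl}=2P'_{ij,kl}.
\end{gathered}
\end{equation}
We need the invariants
\begin{gather*}
 t=\tr(A^3),\quad s=\tr(B^3),\quad x=\tr(A^4),\quad y=\tr(B^4),\quad d=\tr(D^2),\\
 u=\sum P_{ij,kl}P_{ik,jl},\qquad v=\sum P'_{ij,kl}P'_{ik,jl},\qquad
 w=\sum P_{ij,kl}P'_{ik,jl}.
\end{gather*}
We note that $4v=\sum\beta_a^2\beta_b^2\,\tr(X_aX_bX_aX_b)$. The equation $W=Q(W)$ reads
\[
 W_{ijkl}=2P'_{ij,kl}+(P+P')_{ik,jl}-(P+P')_{il,jk}.
\]
Contracting it with $\frac12W_{ijkl}$, with $P_{ik,jl}$ and with $P'_{ik,jl}$, we obtain
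\begin{equation}\label{Relations}
 N=t+3s,\qquad t=x-u+3w,\qquad s=y+v+w.
\end{equation}
\end{Num}

\begin{Lem}\label{Squares}
Put $\Sigma=x+2u$. Then
\[
 d\leq\frac{N^2}4+y,\qquad v\geq\frac d4+\frac y2-\frac{N^2}8,\qquad
 \Sigma\geq\frac{18d}{n+4}-\frac{9N^2}{(n+2)(n+4)}.
\]
\end{Lem}
\begin{proof}
As $2$-forms, the $X_a$ are orthonormal, and
$0\leq\|X_a\wedge X_b\|^2=1+\delta_{ab}-\tr(X_a^2X_b^2)$. Summation with the weights
$\beta_a^2\beta_b^2$ gives the first inequality.

The matrix $X_a$ has eigenvalues $\pm\mathrm i\omega_j$, and possibly $0$, with
$\sum\omega_j^2=1$. On skew-symmetric matrices, $\mathrm{ad}(X_a)$ thus has norm
$\max_{j\neq k}(|\omega_j|+|\omega_k|)\leq\sqrt2$. This is the known commutator
estimate, cp.~\cite{BI}. It shows that
\[
 2\,\tr(X_a^2X_b^2)-2\,\tr(X_aX_bX_aX_b)=-\tr([X_a,X_b]^2)\leq4(1-\delta_{ab}).
\]
The same summation gives $2d-8v\leq N^2-4y$, which is the second inequality.

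Let $T$ be the total symmetrization of the $4$-tensor $P$. Then
$\|T\|^2=\frac13\Sigma$. We have $\sum_kP_{ij,kk}=0$, $\sum_k(P+P')_{ik,jk}=2D_{ij}$
and $\sum_kP'_{ik,jk}=\frac12D_{ij}$, whence $\sum_kT_{ijkk}=D_{ij}$. For a symmetric
matrix $Y$, let $T_Y$ be the total symmetrization of $Y\otimes\id$. Expanding
$\|T-T_Y\|^2\geq0$, we get
\[
 \tfrac13\Sigma\geq2\langle D,Y\rangle-\tfrac16\left((n+4)\|Y\|^2+\tr(Y)^2\right).
\]
The choice $Y=\frac1{n+4}\big(6D-\frac{3N}{n+2}\id\big)$ gives the third inequality.
\end{proof}

We label the factors of $V\otimes V\otimes V$ by $\ZZ/3$. Let $M_j$ be the operator
$M$ acting on the two factors different from $j$, and let $Z$ be the cyclic shift
with $ZM_j=M_{j+1}Z$. We put
\[
 L=M_0+M_1+M_2\qquad\text{and}\qquad\mu_r=\tfrac13\left(\tr(L^r)-\tr(L^rZ)\right).
\]

\begin{Lem}\label{Multiplicity}
For all real $c$ we have $n(1+c)^2\leq\mu_4+2c\mu_3+c^2\mu_2$.
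\end{Lem}
\begin{proof}
The three summands of $L(W_{e_i})_{jkl}$ are the three terms in (\ref{Hamilton}).
Hence
\[L(W_e)=Q(W)_e=W_e.\]
The selfadjoint operator $L$ commutes with $\mathrm{Sym}(3)$. The projection
$\Pi=\frac13(2-Z-Z^{-1})$ maps onto the isotypic component of the $2$-dimensional
simple module. By the Bianchi identity, this component contains the $W_e$. They form
an $n$-dimensional space on which one transposition acts as $-1$. So the eigenvalue
$1$ of $L$ has multiplicity at least $2n$ on the image of $\Pi$. Therefore
$\tr((L^2+cL)^2\Pi)\geq2n(1+c)^2$. The claim follows, as $\tr(L^r\Pi)=2\mu_r$.
\end{proof}

\begin{Lem}\label{Traces}
We have
\begin{align*}
 \mu_2&=2(n-1)N,\\
 \mu_3&=(n-3)t+(n-7)s,\\
 \mu_4&=(n-4)x+(n+4)y+14d-5u-2w-13v.
\end{align*}
\end{Lem}
\begin{proof}
For $\delta=0,1$, the trace of $M_{j_1}\cdots M_{j_r}Z^\delta$ depends only on the
sequence of differences $j_2-j_1,\ldots,j_r-j_{r-1},j_1+\delta-j_r$, up to cyclic
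rotation. Every sequence in $\ZZ/3$ with sum $\delta$ occurs three times in the
expansion of $\tr(L^rZ^\delta)$.

We insert $M=\sum\beta_aX_a\otimes X_a$. In a word in the symbols $1,\ldots,r$, the
symbol $i$ stands for $X_{a_i}$. Square brackets denote the product of the traces of
the enclosed words, summed with the weights $\beta_{a_1}\cdots\beta_{a_r}$. For
example, $[12|12]=\sum\beta_a\beta_b\,\tr(X_aX_b)^2$. Let $Y_j$ be the increasing word
formed by those $i$ with $j_i\neq j$. Then our trace is $[Y_0|Y_1|Y_2]$ for $\delta=0$,
and $[Y_0Y_2Y_1]$ for $\delta=1$. It vanishes if a word has length $1$, or has two
cyclically adjacent equal symbols. This disposes of the sequences $12$, $012$, $021$,
$0012$, $0021$ for $\delta=0$, and of $22$, $022$, $0022$ for $\delta=1$. The remaining
classes are as follows, with $j_1=0$.
\begin{center}
\begin{tabular}{c|l|c|l}
$\delta$ & differences & sequences & trace\\ \hline
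0 & $00$ & 1 & $n[12|12]=2nN$\\
  & $000$ & 1 & $n[123|123]=n(t+s)$\\
  & $111$, $222$ & 2 & $[23|13|12]=-8s$\\
  & $0000$ & 1 & $n[1234|1234]=n(x+y)$\\
  & $0102$ & 4 & $[34|12|1234]=4d$\\
  & $1212$ & 2 & $[24|13|1234]=16v$\\
  & $0111$, $0222$ & 8 & $[34|124|123]=-4(v+w)$\\
  & $1122$ & 4 & $[234|13|124]=4(v+w)$\\ \hline
1 & $01$ & 2 & $[1212]=N$\\
  & $001$ & 3 & $[123123]=t-s$\\
  & $112$ & 3 & $[231213]=-2s$\\
  & $0001$ & 4 & $[12341234]=x-y$\\
  & $0202$ & 2 & $[34121234]=d$\\
  & $1222$ & 4 & $[24123134]=4v$\\
  & $0112$ & 4 & $[34123124]=2(v-w)$\\
  & $0211$ & 4 & $[31241234]=2(v-w)$\\
  & $0121$ & 4 & $[31234124]=u-v$\\
  & $1111$ & 1 & $[23124134]=u+2w+v$
\end{tabular}
\end{center}
The values are obtained as follows. The brackets $[1\ldots r|1\ldots r]$ and
$[1\ldots r1\ldots r]$ equal $\tr(A^r)\pm\tr(B^r)$. A word of length $2$ is removed by
$\tr(X_aX_b)=-2\delta_{ab}$, and a subword $iji$ is replaced by
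$-\beta_{a_j}X_{a_j}$, by (\ref{Rules}). What is left is a multiple of $s$, $d$ or
$v$, or of one of the four sums below. In these, $Y=X_aX_b$ and $Y'=X_{a'}X_{b'}$,
and we use the second line of (\ref{Rules}):
\begin{align*}
 \sum\beta_a\beta_b\beta_c^2\,\tr(YX_c)^2
   &=2\sum(P+P')_{ik,jl}P'_{ij,kl}=2(w+v),\\
 \sum\beta_a\beta_b\beta_c^2\,\tr(YX_cYX_c)
   &=2\sum(P-P')_{ik,jl}P'_{ij,kl}=2(w-v),\\
 \sum\beta_a\beta_b\,\tr(M(Y)^2)
   &=\sum(P+P')_{ik,jl}(P-P')_{ij,kl}=u-v,\\
 \sum\beta_a\beta_b\beta_{a'}\beta_{b'}\,\tr(Y'YY'^TY^T)
   &=\sum(P+P')_{ik,jl}(P+P')_{ij,kl}=u+2w+v.
\end{align*}
The sign for $1122$ comes from the fact that $\tr(X_aX_bX_c)$ is alternating.
Now $\mu_r$ is the total over the sequences of length $r$ with $\delta=0$, minus the
total over those with $\delta=1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Small}]
Suppose that $N\leq1.1$ and $\|A\|_\op^2\leq\frac25$. Then
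$x\leq\frac25\tr(A^2)\leq0.66$. We put $k=n-1\geq3$. From (\ref{Relations}) and
$u=\frac12(\Sigma-x)$ we have
\[
 2s=v+y+\tfrac13N-\tfrac12x+\tfrac16\Sigma,\qquad w=s-y-v,\qquad t=N-3s.
\]
We substitute this in Lemma~\ref{Traces} and use the bound for $v$ in
Lemma~\ref{Squares}. This gives
\begin{align*}
 \mu_3&=(k-2)N-2ks\leq\left(\tfrac23k-2\right)N
   -k\left(\tfrac14d+\tfrac32y-\tfrac18N^2-\tfrac12x+\tfrac16\Sigma\right),\\
 \mu_4&=kx+(k+6)y+14d-12v-\tfrac13N-\tfrac83\Sigma\\
   &\leq kx+ky+11d+\tfrac32N^2-\tfrac13N-\tfrac83\Sigma.
\end{align*}
Lemma~\ref{Multiplicity}, with $c=\frac{k+4}{3k}$, now shows that
\begin{multline*}
 \frac{16(k+1)^3}{9k^2}\leq\frac{4(k+1)}3x-4y+\Big(11-\frac{k+4}6\Big)d
 -\frac{k+28}9\Sigma\\
 +\Big(\frac{2k}3+\frac{17}9-\frac{16}{9k}\Big)N+\frac{k+22}{12}N^2.
\end{multline*}
We insert the bound for $\Sigma$. The coefficient of $d$ becomes
\[
 \frac{55}6-\frac{k+5}6-\frac{46}{k+5}\leq\frac{55}6-2\sqrt{\frac{23}3}<4,
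\]
and $4d-4y\leq N^2$ by Lemma~\ref{Squares}. Hence
\begin{multline*}
 \frac{16(k+1)^3}{9k^2}\leq\frac{4(k+1)}3x
 +\Big(\frac{2k}3+\frac{17}9-\frac{16}{9k}\Big)N\\
 +\Big(\frac{k+34}{12}+\frac{k+28}{(k+3)(k+5)}\Big)N^2.
\end{multline*}
All coefficients on the right are positive. Also
$\frac{k+28}{(k+3)(k+5)}<\frac{21}{10k}$, since $11k^2-112k+315$ has no real root.
With $x\leq0.66$ and $N\leq1.1$ we arrive at
\[
 1.777k+5.33+\frac{5.33}k\leq1.715k+6.39+\frac{0.59}k.
\]
But $0.062k+4.74/k\geq2\sqrt{0.062\cdot4.74}>1.08$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{MainA}(i) and Corollary~\ref{Cubic}]
The diagonal case is Theorem~\ref{Diagonal}. In general, either
$\hat\theta^2<\frac{10}{11}$, or $N\leq\frac{11}{10}$. In the second case,
Propositions~\ref{Small} and \ref{Large} show that $\hat\theta\leq\hat\theta_n$, with
equality only for the balanced product. The values of $\hat\theta_n$ in
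Example~\ref{ProductEx} give (i). The corollary follows from \ref{Standard}.
\end{proof}

\section{Solutions from multiplicative characters}

A diagonal Weyl tensor on $\RR^{\FF_q}$ which is invariant under translations has
the form $W_{abab}=\phi(b-a)$, for an even real function $\phi$ with $\phi(0)=0$ and
$\sum\phi(a)=0$. By \cite[Thm.~6.1]{DGK}, the equation $Q(W)=\theta W$ is equivalent to
\begin{equation}\label{Convolution}
 \phi^2+\phi*\phi=\theta\phi+\|\phi\|^2\delta_0,
\end{equation}
where $*$ is the additive convolution, and $\hat\theta=|\theta|/(\sqrt q\,\|\phi\|)$.
Since $\phi$ is even, its stabilizer in $\FF_q^\times$ contains $-1$, and it is a
proper subgroup if $\phi\neq0$. It has index $m$ precisely if the multiplicative
characters occurring in $\phi$ generate a group of order $m$. We show that there are
no further restrictions. We put
\[
 \eps=q^{-1/2}\qquad\text{and}\qquad\gamma(m)=\frac{m-2}{\sqrt{m-1}}.
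\]

\begin{Thm}\label{CharThm}
Let $H\subseteq\FF_q^\times$ be a subgroup of index $m\geq2$ with $-1\in H$. Then
(\ref{Convolution}) has a solution with stabilizer $H$, with $\theta\geq0$, and with
\[
 (1-\eps)\frac{\gamma(m)}{\sqrt{q-1}}\leq\hat\theta\leq
 (1+\eps)\frac{\gamma(m)}{\sqrt{q-1}}.
\]
The upper bound holds for all nonzero $H$-invariant solutions. If $q\geq4m^2$, then
there are exactly $2^{m-1}-1$ of them, up to scaling.
\end{Thm}
\begin{proof}
By their values on the cosets of $H$, we identify the $H$-invariant functions $\phi$
as above with the vectors in $E=\{y\in\RR^m\mid\sum y_i=0\}$. Among all $H$-invariant
real functions, the orthogonal complement of $E$ is spanned by $1$ and $\delta_0$.
Equation (\ref{Convolution}) holds as soon as it holds modulo this complement, because
both sides have the same sum and the same value at $0$.

For a nontrivial additive character $\psi$, the Fourier transform
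$\hat\phi(a)=\eps\sum_b\phi(b)\psi(ab)$ preserves $E$ and its complement. It induces
an orthogonal involution $U$ of $E$, and maps $\phi*\phi$ to $\sqrt q\,\hat\phi^2$.
Let $y^{[2]}$ denote the projection of $(y_1^2,\ldots,y_m^2)$ to $E$. In terms of
$y=\hat\phi$ and $\vartheta=\eps\theta$, equation (\ref{Convolution}) becomes
\begin{equation}\label{Fourier}
 y^{[2]}+\eps U\big((Uy)^{[2]}\big)=\vartheta y,\qquad\text{with}\quad
 \hat\theta=\sqrt{\frac m{q-1}}\,\frac{|\vartheta|}{\|y\|}.
\end{equation}
This is the Lagrange equation for $f(y)=\sum y_i^3+\eps\sum(Uy)_i^3$ on the unit
sphere of $E$, and $\vartheta=f(y)$. The maximum of $\sum y_i^3$ on this sphere is
$\gamma(m)/\sqrt m$, see \cite{Oku}. So all solutions satisfy the upper bound, and a
maximum point of $f$ is a solution which satisfies the lower bound.

Suppose that the stabilizer of this solution has index $m'<m$. Then $m'\geq2$
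divides $m$, and our two bounds give
\[
 (1-\eps)\gamma(m)\leq(1+\eps)\gamma(m').
\]
In particular $m'\geq3$. As $\gamma(m)^2/m$ is increasing, we have
$\gamma(m)\geq\sqrt2\,\gamma(m')$, which forces $q<34$. The remaining pairs $(q,m)$ are
\[
 (13,6),\ (16,15),\ (17,8),\ (19,9),\ (25,6),\ (25,12),\ (29,14),\ (31,15).
\]
For the first four, $\gamma(m)/\gamma(m')>1.9$ and $\frac{1+\eps}{1-\eps}<1.8$. For
the others, $\gamma(m)/\gamma(m')>1.6$ and $\frac{1+\eps}{1-\eps}\leq1.5$. Hence the
stabilizer is $H$.

Now let $q\geq4m^2$. For $m=2$ the space $E$ is a line, so we may assume $m\geq3$.
For a nonempty proper subset $I\subseteq\{1,\ldots,m\}$, let $a$ be the projection of
its characteristic function to $E$. Then $\frac23\leq\|a\|^2\leq\frac m4$. Let $\pi$ be
the orthogonal projection of $E$ onto $E_I=E\cap a^\perp$, and let $J$ be the isometry
of $E_I$ which changes the signs outside $I$. For $y=a+z$, with $z\in E_I$, we have
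\[
 y^{[2]}=(1-2|I|/m)y+Jz+z^{[2]}.
\]
Put $G(z)=z^{[2]}+\eps U((Uy)^{[2]})$. The component of (\ref{Fourier}) along $a$
determines $\vartheta$, and the other component then says that $z$ is a fixed point of
\[
 \Phi(z)=J\left(\frac{\langle G(z),a\rangle}{\|a\|^2}z-\pi G(z)\right).
\]
On the ball $\|z\|\leq\frac15$ we have $\|G\|\leq\|z\|^2+\eps\|y\|^2<0.18$ and
$\|dG\|_\op\leq2\|z\|+2\eps\|y\|<0.7$. For fixed $z$, the linear map which sends $G$ to
$\Phi$ has norm at most $(1+\|z\|^2/\|a\|^2)^{1/2}<1.03$. Therefore
\[
 \|\Phi\|<\tfrac15\qquad\text{and}\qquad
 \|d\Phi\|_\op\leq1.03\cdot0.7+0.18\sqrt{3/2}<1.
\]
So $\Phi$ has a fixed point in the ball, and $\id-d\Phi$ is invertible there. The
largest gap between the ordered entries of $y$ separates $I$ from its complement.
We have thus found $2^{m-1}-1$ pairwise nonproportional solutions.

We view (\ref{Fourier}) as a system of $m-1$ quadrics in $\CC\mathrm P^{m-1}$, with
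coordinates $(y:\vartheta)$. Our solutions are isolated zeros, and so is $(0:1)$. By
B\'ezout's inequality \cite[Ex.~12.3.1]{Ful}, the zero set has at most $2^{m-1}$
irreducible components. Hence there are no other solutions.
\end{proof}

\begin{Ex}[Prime dimensions]
Let $p\geq7$ be a prime and $H=\{\pm1\}$. We obtain a solution
$R=W+\frac\theta{p-1}\id$ with $\theta>0$. The pairs $\{a,b\}$ with $R_{abab}\neq0$ are
the edges of a nonempty Cayley graph of $\ZZ/p$, which is connected. So the image of
$R$ generates the Lie algebra $\mathfrak{so}(p)$, and $R$ is not a product.
\end{Ex}

\section{Concluding remarks}

As explained in \cite{Pol}, the sharp cubic inequality has a geometric consequence.

\begin{Cor}
Consider a compact connected Einstein manifold of dimension $n\geq33$, with Einstein
constant $\tau>0$. If $\sqrt2\,\hat\theta_n\|W\|\leq\tau$ at every point, then it is
locally isometric to a round sphere or to a balanced product.
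\end{Cor}
\begin{proof}
On such a manifold, $\Delta W=2\tau W-2Q(W)$. We pair this with $W$ and integrate.
Corollary~\ref{Cubic} shows that $\nabla W=0$. So the manifold is locally symmetric,
and $Q(W)=\tau W$. If $W\neq0$, then $\hat\theta\geq\hat\theta_n$, and we are in the
equality case of Theorem~\ref{MainA}(i).
\end{proof}

The number $33$ comes from the constant $\frac{11}{10}$ in Propositions~\ref{Large}
and \ref{Small}, and we do not expect it to be optimal. For $5\leq n\leq32$ our
results leave the maximum of $\hat\theta^2$ over all solutions undetermined. By
Examples~\ref{ProductEx} and \ref{CPEx} it is at least
$\max\{\frac34,\hat\theta_n^2\}$, which is the expected value, and by
Theorem~\ref{MainA} it is less than $\frac{10}{11}$.

\begin{thebibliography}{99}

\bibitem{BI} A.~M. Bloch and A. Iserles, Commutators of skew-symmetric matrices,
Internat. J. Bifur. Chaos {\bf15} (2005), 793--801.

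\bibitem{BW} C. B\"ohm and B. Wilking, Manifolds with positive curvature operators
are space forms, Ann. of Math. {\bf167} (2008), 1079--1097.

\bibitem{Cat} G. Catino, Integral pinched shrinking Ricci solitons,
arXiv:1509.07416.

\bibitem{DGK} C. Deninger, T. Grundh\"ofer and L. Kramer, Weyl tensors, strongly
regular graphs, multiplicative characters, and a quadratic matrix equation,
J. Algebra {\bf656} (2024), 170--195. Numbering as in arXiv:2204.02706.

\bibitem{Fox} D.~J.~F. Fox, The commutative nonassociative algebra of metric
curvature tensors, arXiv:1901.04012.

\bibitem{FH} H. Fu and H. He, On compact Riemannian manifolds with harmonic Weyl
curvature, arXiv:1810.06301.

\bibitem{Ful} W. Fulton, \emph{Intersection Theory}, second edition, Springer, 1998.

\bibitem{Hui} G. Huisken, Ricci deformation of the metric on a Riemannian manifold,
J. Differential Geom. {\bf21} (1985), 47--62.

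\bibitem{Jae} F. J\"ager, \emph{An algebraic characterization of the Weyl curvature
of $S^m\times S^m$}, PhD thesis, Universit\"at M\"unster, 2016.

\bibitem{Oku} M. Okumura, Hypersurfaces and a pinching problem on the second
fundamental tensor, Amer. J. Math. {\bf96} (1974), 207--213.

\bibitem{Pol} K. Poljsak, Towards finding the second best Einstein metric in low
dimensions, arXiv:2311.02404.

\end{thebibliography}

\end{document}
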